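# Sharp endpoint estimates for the Kunze-Stein phenomenon and the noncentered maximal operator in arbitrary rank

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $G$ be a noncompact connected semisimple Lie group with finite center, of real rank $r$ and with $m$ positive indivisible restricted roots. We determine, up to a constant factor, the supremum of $\int_{E_3}\chi_{E_1}*\chi_{E_2}$ over all sets of three prescribed measures. In particular,

$$L^{2,1}(\log L)^{\kappa}(G)*L^{2,1}(G)\subseteq L^{2,\infty}(G),\qquad \kappa=m+\tfrac{r-3}{2},$$

and $\kappa$ cannot be lowered. It also follows that the Riesz-Sobolev rearrangement inequality holds on $G$ up to a constant. For the noncentered maximal operator on $G/K$ we prove the sharp bound

$$|\{\mathcal M_2\chi_E>\lambda\}|\le C\lambda^{-2}\log^{2m-2}(e/\lambda)\,|E|,\qquad 0<\lambda<1.$$

Thus $\mathcal M_2$ maps $L^{2,1}$ to $L^{2,\infty}$ only in rank one, which settles a question of Ionescu.

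## 1. Introduction

Throughout the paper $G$ is a noncompact connected semisimple Lie group with finite center. The Kunze-Stein phenomenon, found in [14] for $\mathrm{SL}(2,\mathbb R)$ and established in general by Cowling [4], is the inclusion

$$L^p(G)*L^2(G)\subseteq L^2(G),\qquad 1\le p<2. \tag{1.1}$$

Every such inclusion is meant to carry the corresponding norm inequality. In real rank one, Lorentz spaces give finer information. Cowling, Meda and Setti (see [5]) proved, among other things, that

$$L^{p,1}(G)*L^p(G)\subseteq L^p(G),\qquad 1<p<2, \tag{1.2}$$

and Ionescu [9] obtained the endpoint estimate

$$L^{2,1}(G)*L^{2,1}(G)\subseteq L^{2,\infty}(G). \tag{1.3}$$

He also pointed out that these rank one results fail in higher rank. Our first goal is to find what takes their place.

Let $r$ be the real rank of $G$ and $m$ the number of positive indivisible restricted roots, so that $m=1$ exactly when $r=1$. Let $\rho$ be the half-sum of the positive roots, counted with multiplicity. Using the Cartan decomposition $G=K\exp(\overline{\mathfrak a_+})K$, define

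$$\ell(ke^Hk')=\rho(H),\qquad \Omega_s=\{g\in G:\ell(g)\le s\}.$$

For nonnegative functions put

$$T(f_1,f_2,f_3)=\iint_{G\times G}f_1(g)f_2(h)f_3(gh)\,dg\,dh,$$

and identify sets with their characteristic functions. Since $T(E_1,E_2,E_3)=T(E_1^{-1},E_3,E_2)=T(E_3,E_2^{-1},E_1)$, we may order three sets by their measures.

THEOREM A. *Let $E_1,E_2,E_3\subset G$ have measures $0<v_1\le v_2\le v_3<\infty$, and let $D=[v_1v_2v_3\log^{r-1}(e+v_1)]^{1/2}$. Then*

$$T(E_1,E_2,E_3)\le C\min\Big\{v_1v_2,\ D\log^{m-1}\Big(e+\frac{v_1v_2}{D}\Big)\Big\}. \tag{1.4}$$

*The opposite inequality holds, with another constant, whenever $E_j=\Omega_{s_j}$ for $j=1,2,3$. Both constants depend only on $G$.*

As $|\Omega_s|$ takes every positive value, (1.4) is sharp for every triple of measures. To extract the endpoint estimate, let $\kappa=m+(r-3)/2$ and

$$\|f\|_{L^{p,1}(\log L)^a}=\int_0^\infty v(\lambda)^{1/p}\log^a(e+v(\lambda))\,d\lambda,\qquad v(\lambda)=|\{|f|>\lambda\}|.$$

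Since $v_1v_2/D\le v_1^{1/2}$, the right-hand side of (1.4) is at most $C(v_1v_2v_3)^{1/2}\log^\kappa(e+v_1)$. It is comparable to this quantity when $v_1=v_2=v_3\ge1$. Integrating over level sets, we find that for $a_1,a_2,a_3\ge0$ the inequality

$$T(f_1,f_2,f_3)\le C\prod_j\|f_j\|_{L^{2,1}(\log L)^{a_j}}$$

holds if and only if $a_1+a_2+a_3\ge\kappa$. In particular,

$$L^{2,1}(\log L)^\kappa(G)*L^{2,1}(G)\subseteq L^{2,\infty}(G), \tag{1.5}$$

and no smaller exponent will do. In rank one $\kappa=0$, and for $\mathrm{SL}(n,\mathbb R)$ one has $\kappa=(n^2-4)/2$.

Our second theorem concerns the symmetric space $X=G/K$ with its Killing metric, and the operator

$$\mathcal M_2f(x)=\sup_{B\ni x}\frac1{|B|}\int_B|f|,$$

where $B$ runs over all balls containing $x$. Ionescu proved that $\mathcal M_2$ is bounded on $L^p(X)$ for $p>2$ in every rank [10], and from $L^{2,1}(X)$ to $L^{2,\infty}(X)$ in rank one [9]. The endpoint in higher rank was left open in [9].

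THEOREM B. *For $0<\lambda<1$,*

$$\sup_{0<|E|<\infty}\frac{|\{\mathcal M_2\chi_E>\lambda\}|}{|E|}\approx\lambda^{-2}\log^{2m-2}(e/\lambda).$$

*In particular, if $r\ge2$ then $\mathcal M_2$ is not bounded from $L^{2,1}(X)$ to $L^{2,\infty}(X)$.*

Section 2 contains notation and an estimate for product measures on the boundary of $X$. Theorem B is proved in Section 3. The main difficulty in Theorem A is that a set of measure $v$ can have arbitrarily large diameter. Section 4 provides the concentration lemma that lets us cut such a set into pieces of diameter $O(\log v)$, and Section 5 completes the proof. In Section 6 we deduce a rearrangement inequality and the sharp form of (1.2) in every rank, for $1<p\le2$.

We close with some remarks on earlier work. The passage to the boundary is a form of Herz's principle [8], and the rearrangement on $K$ in Section 5 is adapted from [9]. We use (1.3) for the rank one case of (1.4), and we use (1.1) and the $L^p$ theorem of [10] as inputs. The horospherical approach to maximal operators comes from Strömberg [18] and Ionescu. Polynomial factors in the volumes of intersections of translated shells, which are behind our lower bounds, are discussed by Brumley, Marshall, Matz and Peterson [3]. Rearrangement inequalities on semisimple groups are also the subject of [11], which we have not been able to consult. We claim no novelty in rank one.

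## 2. Preliminaries

Standard facts quoted without reference can be found in [6] and [7]. Let $G=KAN$ be an Iwasawa decomposition, $P=MAN$ the minimal parabolic subgroup, $\overline N$ the group opposite to $N$, and $o=K\in X$. Write $g\in\mathbf k(g)e^{H(g)}N$ and $g\in Ke^{H^+(g)}K$ with $H^+(g)\in\overline{\mathfrak a_+}$. The letter $\alpha$ always denotes a simple root, and $\beta$ a positive indivisible root. Unless indicated otherwise, the constants $C,c>0$ and those implicit in $\approx$ depend only on $G$ and its Haar measure.

Rescale the metric so that $|\rho|=1$. Let $H_\rho\in\mathfrak a_+$ be dual to $\rho$, and write $H=\rho(H)H_\rho+H^\perp$. We have $d(go,o)=|H^+(g)|\approx\ell(g)$, and

$$|H(g)|\le|H^+(g)|,\qquad |H^+(gh)-H^+(h)|\le|H^+(g)|. \tag{2.1}$$

In the coordinates $g=ke^Hk'$ and $g=\bar ne^Hk$, Haar measure is, respectively,

$$dg=J(H)\,dk\,dH\,dk',\qquad dg=Ce^{2\rho(H)}\,d\bar n\,dH\,dk. \tag{2.2}$$

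Here $J(H)\le Ce^{2\rho(H)}$, and the two sides are comparable at any fixed positive distance from the walls. One has $|\Omega_s|\approx s^{\dim X}$ for $s\le1$, while

$$|\Omega_s|\approx s^{r-1}e^{2s},\qquad |B(o,s)|\approx s^{(r-1)/2}e^{2s}\qquad(s\ge1). \tag{2.3}$$

Let $G$ act on $\bigwedge^{\dim\mathfrak n}\mathfrak g$, with the usual $K$-invariant inner product. Let $\xi$ be a unit vector in $\bigwedge^{\dim\mathfrak n}\mathfrak n$ and $\Pi$ the orthogonal projection onto $\xi$. This vector has weight $2\rho$, and all other weights are strictly lower. Hence $|g\xi|=e^{2\rho(H(g))}$, and the operator norm of $g$ is $e^{2\ell(g)}$. In particular $\Omega_s\Omega_t\subset\Omega_{s+t}$; also $\Omega_s^{-1}=\Omega_s$. Put $\Delta(k)=|\langle k\xi,\xi\rangle|$. For $H\in\overline{\mathfrak a_+}$,

$$\|e^{-2\rho(H)}e^H-\Pi\|\le\max_\alpha e^{-\alpha(H)},\qquad \Delta(k)\le e^{-2\rho(H)}|e^Hk\xi|\le1. \tag{2.4}$$

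Let $\sigma$ be the $K$-invariant probability measure on $G/P=K/M$. For $x=go$ let $\sigma_x=g\sigma$; its density at $kM$ is $|g^{-1}k\xi|^{-1}\le e^{2\ell(g)}$. Put $Y(\bar n)=\rho(H(\bar n))$, a proper nonnegative function on $\overline N$. On the open cell $\overline N\subset G/P$ we have $d\sigma=e^{-2Y}d\bar n$ and $\Delta(\mathbf k(\bar n))=e^{-2Y(\bar n)}$.

Each $\beta$ determines a connected rank one subgroup, with corresponding objects $K_\beta$, $\overline N_\beta$, $Y_\beta$. Let $q_\beta=\dim\mathfrak g_\beta+2\dim\mathfrak g_{2\beta}$. For $x=\exp(U+V)$, with $U\in\mathfrak g_{-\beta}$ and $V\in\mathfrak g_{-2\beta}$, and for suitable Euclidean norms,

$$e^{Y_\beta(x)}=[(1+|U|^2)^2+|V|^2]^{q_\beta/4}\approx(1+|x|)^{q_\beta}, \tag{2.5}$$

where $|x|=(|U|^4+|V|^2)^{1/4}$. If $\alpha$ is simple and $x\in\overline N_\alpha$, then $H(x)=Y_\alpha(x)H_\alpha$, where $H_\alpha$ is the multiple of the coroot with $\rho(H_\alpha)=1$.

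For $\operatorname{Re}z>0$, the standard intertwining operator with parameter $z\rho$ acts on functions on $K/M$ by

$$I_zf(k)=\int_Kf(kk')\Delta(k')^{(z-1)/2}\,dk'.$$

By the Gindikin-Karpelevich formula, there are numbers $h_\beta>0$ such that

$$\mathbf c(z):=I_z1=\int_{\overline N}e^{-(1+z)Y}d\bar n=C\prod_\beta\int_{\overline N_\beta}e^{-(1+h_\beta z)Y_\beta}dx. \tag{2.6}$$

The expression of this function through gamma functions shows that it has no zeros in $\operatorname{Re}z>0$, and that

$$|\mathbf c(z)|\approx|z|^{-m}(1+|z|)^{m-\frac12\dim\overline N},\qquad 0<\operatorname{Re}z\le1. \tag{2.7}$$

We also need the bound

$$\|I_z\|_{L^2(K/M)\to L^2(K/M)}\le|\mathbf c(z)|,\qquad\operatorname{Re}z>0. \tag{2.8}$$

To see it, recall that $I_z$ is a product of $m$ rank one intertwining operators, with parameters $\zeta=h_\beta z$ [17]. On each $K_\beta$-type, such an operator is a scalar: its value on constants, multiplied by a sign and by finitely many factors $(a-\zeta)/(a+\zeta)$ with $a>0$ ([12], [13]; see also [7, Ch. III, §11]). These factors have modulus at most $1$.

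LEMMA 1. *Let $y\ge1$.*

(a) $\sigma\{\Delta\le e^{-2y}\}\approx y^{m-1}e^{-y}$.

(b) *If $\alpha(H_1),\alpha(H_2)\ge4y$ for all simple roots $\alpha$, then the set of $k\in K$ with $\ell(e^{H_1}ke^{H_2})\le\rho(H_1+H_2)-y$ has measure at least $cy^{m-1}e^{-y}$.*

*Proof of Lemma* 1. By (2.6), the image of $e^{-Y}d\bar n$ under $Y$ is a convolution of $m$ measures on $[0,\infty)$. By (2.5), each of them gives mass $\approx1$ to every unit interval in $[0,\infty)$. For $t\ge1$, the convolution therefore gives mass at most $Ct^{m-1}$ to $[t,t+1]$, and at least $ct^{m-1}$ to $[t,t+m+1]$. Part (a) follows, since $\sigma\{\Delta\le e^{-2y}\}=\int_{Y\ge y}e^{-2Y}d\bar n$.

For (b), (2.4) gives

$$\|e^{H_1}ke^{H_2}\|\le e^{2\rho(H_1+H_2)}(\Delta(k)+2e^{-4y}).$$

The last factor is at most $e^{-2y}$ when $\Delta(k)\le e^{-2(y+1)}$. Now apply (a). □

For $1<p\le2$ let $\varphi_p(g)=\int_K|gk\xi|^{-1/p'}dk$, an elementary spherical function. Then

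$$\varphi_p\approx e^{-2\ell/p'}\quad(p<2),\qquad \varphi_2(e^H)\approx e^{-\rho(H)}\prod_\beta(1+\beta(H))\quad(H\in\overline{\mathfrak a_+}). \tag{2.9}$$

The first estimate, whose constants depend on $p$, follows from (2.4) and Lemma 1(a). The second is due to Anker [1].

The next proposition extends the upper bound in Lemma 1(a) to arbitrary densities. Its proof uses an analytic family, in the manner of [14] and [4].

PROPOSITION 2. *Suppose $r\ge2$. Let $f,f'$ be probability densities on $K/M$ and put $W(k,k')=f(k)f'(k')\Delta(k^{-1}k')$. Then*

$$\iint_{W\le e^{-2y}}f(k)f'(k')\,dk\,dk'\le Cy^{m-1}e^{-y},\qquad y\ge1.$$

*Proof of Proposition* 2. Restricting $f$ and $f'$ to the sets where they are at most $j$, and letting $j\to\infty$, we may assume that they are bounded and have integrals at most $1$. Write $W=e^{-2Z}$ and

$$F(z)=\iint ff'e^{(1-z)Z}\,dk\,dk'=\int_Kf^{(1+z)/2}\,I_z\big(f'^{(1+z)/2}\big)\,dk.$$

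Consider the holomorphic function $F(z)\mathbf c(z)^{-1}(1+z)^{-\dim\overline N}$ in the strip $0<\operatorname{Re}z\le1$. By (2.8), its modulus on the line $\operatorname{Re}z=\theta$ is at most $(\int f^{1+\theta}\int f'^{1+\theta})^{1/2}$. This is bounded in $\theta$, and its limit as $\theta\to0$ is at most $1$. On the line $\operatorname{Re}z=1$ we have $|F|\le1$, so by (2.7) the modulus is at most $C$ there. The three lines theorem and (2.7) give

$$|F(z)|\le C|z|^{-m}(1+|z|)^{C},\qquad0<\operatorname{Re}z\le1.$$

For $t\ge1$ take $\theta=1/t$. Since $m\ge2$,

$$\iint ff'e^{(1-\theta)Z}e^{-(Z-t)^2}\,dk\,dk'=\frac1{2\sqrt\pi}\int_{\mathbb R}F(\theta+i\tau)e^{i\tau t-\tau^2/4}\,d\tau\le Ct^{m-1}.$$

Hence the integral of $ff'$ over $\{t\le Z\le t+1\}$ is at most $Ct^{m-1}e^{-t}$. Sum over $t=y,y+1,\dots$. □

## 3. Proof of the maximal theorem

For functions on $\overline N$ define

$$\mathcal N_\beta u(\bar n)=\sup_{t>0}t^{-q_\beta}\int_{x\in\overline N_\beta,\ |x|\le t}|u(\bar nx)|\,dx.$$

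These Hardy-Littlewood operators are bounded on $L^p(\overline N)$ for $1<p\le\infty$. They commute with left translations and with conjugation by $A$. Fix a reduced expression $s_{\alpha_1}\cdots s_{\alpha_m}$ for the longest element of the Weyl group. The following lemma is a real-variable version of the Gindikin-Karpelevich reduction, suggested by the string parametrization of crystal bases.

LEMMA 3. *There are a compact neighborhood $\omega$ of the identity in $\overline N$, a composition $\mathcal N$ of finitely many operators $\mathcal N_\beta$, and a constant $C_1$ such that*

$$\int_{|H(\bar n)-Z|\le1}u(\bar n)\,d\bar n\le Ce^{\rho(Z)}\mathcal P(Z)\,\mathcal Nu(\bar n_*)$$

*for all $u\ge0$, $Z\in\mathfrak a$ and $\bar n_*\in\omega$. Here $\mathcal P(Z)$ is the number of $(j_1,\dots,j_m)\in\mathbb Z_{\ge0}^m$ with $|Z-\sum j_iH_{\alpha_i}|\le C_1$.*

*Proof of Lemma* 3. Let $P_\alpha=K_\alpha P$ be the parabolic subgroup attached to $\alpha$. Let $\mathbb E_\alpha u(k)=\int_{K_\alpha}u(kk')\,dk'$ denote the average over the fibers of $G/P\to G/P_\alpha$. Put $\omega=\{Y\le C'\}$, regarded also as a subset $\mathcal G_0$ of $G/P$, and define

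$$\mathcal G_i=\{\mathbb E_{\alpha_i}\chi_{\mathcal G_{i-1}}\ge1/2\},\qquad i=1,\dots,m.$$

Then

$$1-\chi_{\mathcal G_m}\le2^m\,\mathbb E_{\alpha_m}\cdots\mathbb E_{\alpha_1}(1-\chi_{\mathcal G_0}). \tag{3.1}$$

The product map $K_{\alpha_m}\times\dots\times K_{\alpha_1}\to G/P$ is real analytic and has a connected domain. It is onto because $P_{\alpha_m}\cdots P_{\alpha_1}=G$. It therefore sends Haar measure to an absolutely continuous measure. Since $\sigma(\mathcal G_0)\to1$ as $C'\to\infty$, the right-hand side of (3.1) tends to $0$ uniformly. We fix $C'$ so that $\mathcal G_m=G/P$.

For $S\subset\mathfrak a$, let $A_i(u,S)$ be the integral of $u\,d\bar n$ over $\{\bar n\in\mathcal G_i:H(\bar n)\in S\}$. We claim that

$$A_i(u,S)\le C\sum_{j\ge0}e^jA_{i-1}(\mathcal N_{\alpha_i}u,\ S^+-jH_{\alpha_i}), \tag{3.2}$$

where $S^+$ is the neighborhood of $S$ of some fixed radius.

Write $\alpha=\alpha_i$. The set $\mathcal G_i\cap\overline N$ is a union of cosets $\bar n\overline N_\alpha$, each of which is a fiber with one point removed. It suffices to prove (3.2) on each such coset. We have $G=KA\overline N_\alpha N^\alpha$, where $N^\alpha$ is the unipotent radical of $P_\alpha$. So the coset contains a point $\bar n_1\in kaN^\alpha$, for some $k\in K$ and $a\in A$. Parametrize it by $\bar n(x)=\bar n_1a^{-1}xa$, $x\in\overline N_\alpha$. Then $\bar n(x)\in kxaN^\alpha$, and hence

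$$H(\bar n(x))=\log a+Y_\alpha(x)H_\alpha.$$

Moreover, the averaging measure on the fiber is $e^{-2Y_\alpha(x)}dx$, when $dx$ is suitably normalized.

Choose $C''$ so that $\{Y_\alpha\le C''\}$ has probability at least $3/4$. The set

$$\Theta=\{x_0:Y_\alpha(x_0)\le C'',\ \bar n(x_0)\in\mathcal G_{i-1}\}$$

has probability at least $1/4$, and so Haar measure at least $1/4$. By (2.5), for every $x_0\in\Theta$,

$$\int_{j\le Y_\alpha<j+1}u(\bar n(x))\,dx\le Ce^j\mathcal N_\alpha u(\bar n(x_0)).$$

If $H(\bar n(x))\in S$ for some $x$ with $j\le Y_\alpha(x)<j+1$, then $H(\bar n(x_0))\in S^+-jH_\alpha$ for all $x_0\in\Theta$. Integrating over $\Theta$ and summing in $j$ gives (3.2).

Apply (3.2) $m$ times, starting from the unit ball about $Z$. Since $H$ is bounded on $\omega$, only tuples with $|Z-\sum j_iH_{\alpha_i}|\le C_1$ contribute. For these, $\sum j_i\le\rho(Z)+C_1$. Thus the integral in the lemma is at most

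$$Ce^{\rho(Z)}\mathcal P(Z)\int_\omega\mathcal N_{\alpha_1}\cdots\mathcal N_{\alpha_m}u\,d\bar n.$$

Finally, list the roots $\beta_1,\dots,\beta_m$ by increasing height. The product map $\prod\overline N_{\beta_i}\to\overline N$ is a diffeomorphism preserving Haar measure, and $\omega^{-1}\omega$ lies in a product of balls. Hence $\int_\omega u'\le C\mathcal N_{\beta_1}\cdots\mathcal N_{\beta_m}u'(\bar n_*)$ for $u'\ge0$ and $\bar n_*\in\omega$. □

*Proof of Theorem* B. Choose $C_2$ with $d(\bar no,o)\le C_2$ on $\omega$, and let

$$\mathcal C_R=\{H\in\mathfrak a:R-C_2-2\le\rho(H)\le R-C_2-1,\ |H^\perp|\le\sqrt R\}.$$

If $R\ge R_0$, with $R_0$ large, then $|H|<R-C_2$ and $\alpha(H)\ge cR$ on $\mathcal C_R$. By (2.2) and (2.3), each of the sets $\omega\exp(\mathcal C_R)o$ and $K\exp(\mathcal C_R)o$ fills a fixed proportion of $B(o,R)$.

We begin with the upper bound. Balls of radius at most $R_0$ define an operator of weak type $(1,1)$, so we consider only larger ones. Write $f(\bar n,H)$ for $f(\bar ne^Ho)$, and let $\mathcal N$ act in the first variable. Let $\mathcal M^\perp$ be the Hardy-Littlewood operator in the variable $H^\perp$ (the identity if $r=1$). Choose a lattice $\Lambda\subset\mathfrak a$ that meets every ball of radius $1$, and define

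$$\mathcal Vf(\bar n,H)=\int_{-C_2-3}^\infty e^{-3\tau/2}\mathcal M^\perp f(\bar n,H-\tau H_\rho)\,d\tau,$$

$$\mathcal Sf(\bar n,H)=\sum_{Z\in\Lambda}e^{-\rho(Z)}\mathcal P(Z)\,\mathcal N\mathcal Vf(\bar n,H-Z).$$

We claim that if $f\ge0$, $R\ge R_0$ and $B=B(o,R)$, then

$$\frac1{|B|}\int_Bf\le C\,\mathcal Sf(\bar n_*,H_*)\qquad\text{for all }\bar n_*\in\omega,\ H_*\in\mathcal C_R. \tag{3.3}$$

By (2.1), $\bar ne^Ho\in B$ implies $|H+H(\bar n)|\le R$. Thus

$$\int_Bf\le C\int_{\overline N}\int_{|U|\le R}f(\bar n,U-H(\bar n))e^{2\rho(U)}\,dU\,e^{-2Y(\bar n)}\,d\bar n.$$

Suppose $|H(\bar n)-Z|\le1$. On the slice $\rho(U)=R-t$, $t\ge0$, we have $|U^\perp|\le\sqrt{2Rt}$. Therefore $U-H(\bar n)$ differs from $H_*-Z-\tau H_\rho$ by a vector in $\ker\rho$ of length at most $C\sqrt{R(1+t)}$. Here $\tau-t$ is bounded and independent of $t$, and $\tau\ge-C_2-3$. As $e^{-2t}(1+t)^{(r-1)/2}\le Ce^{-3t/2}$, the inner integral is at most $C|B|\,\mathcal Vf(\bar n,H_*-Z)$. Summing over $Z\in\Lambda$ and applying Lemma 3 proves (3.3).

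Now take $f=\chi_E$. The sum of $\mathcal P(Z)$ over the $Z\in\Lambda$ with $t\le\rho(Z)\le t+1$ is at most $C(1+|t|)^{m-1}$, and it vanishes for $t<-C$. Split $\mathcal S=\mathcal S'+\mathcal S''$ according to whether $\rho(Z)\le y$ or $\rho(Z)>y$, where $y\ge1$. Translation by $Z$ in the variable $H$ has norm $e^{4\rho(Z)/3}$ on $L^{3/2}(X)$. So $\mathcal V$ is bounded on $L^{3/2}$ and on $L^\infty$, and

$$\|\mathcal S'f\|_{3/2}\le Cy^{m-1}e^{y/3}|E|^{2/3},\qquad\|\mathcal S''f\|_\infty\le Cy^{m-1}e^{-y}.$$

Let $F=\{C\mathcal Sf>\lambda\}$, with $C$ as in (3.3). Let $y$ be the largest solution of $y^{m-1}e^{-y}=\varepsilon\lambda$, for a small constant $\varepsilon$. Chebyshev's inequality gives

$$|F|\le Ce^{2y}|E|\le C\lambda^{-2}\log^{2m-2}(e/\lambda)|E|.$$

The operator $\mathcal S$ commutes with the action of $\overline NA$, which is transitive on $X$. Hence (3.3) shows that every ball $B$ of radius at least $R_0$ with $|B\cap E|>\lambda|B|$ satisfies $|B\cap F|\ge c|B|$. The union of these balls lies in $\{\mathcal M_2\chi_F\ge c\}$. That set has measure at most $C|F|$, because $\mathcal M_2$ is bounded on $L^3(X)$ [10].

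For the lower bound, fix $y\ge1$. Choose $s$ with $\alpha(sH_\rho)\ge4y$ for all $\alpha$. Then choose $R\ge\max(s^2,R_0)$ so large that $\alpha(H)\ge4y$ on $\mathcal C_R$. The $K$-invariant set

$$E=\{go:\ell(g)\le R+s-y,\ |H^+(g)^\perp|\le2\sqrt R\}$$

has measure at most $Ce^{2(s-y)}|B(o,R)|$. By Lemma 1(b) and (2.1), for each $H\in\mathcal C_R$ we have $e^{sH_\rho}ke^Ho\in E$ for a set of $k$ of measure at least $cy^{m-1}e^{-y}$. So $E$ fills at least a proportion $cy^{m-1}e^{-y}$ of every ball $B(k_1e^{sH_\rho}o,R)$, $k_1\in K$.

These balls cover $K\exp(sH_\rho+\mathcal C_R)o$, whose measure is at least $ce^{2s}|B(o,R)|$. Thus

$$|\{\mathcal M_2\chi_E\ge cy^{m-1}e^{-y}\}|\ge ce^{2y}|E|.$$

This is the lower bound for small $\lambda$. For the remaining $\lambda$ it is trivial. □

## 4. A concentration lemma

From now on, a measure on $G/P$ is positive, finite and absolutely continuous. We write $\|\mu\|$ for the mass of $\mu$, and $\mu\wedge\mu'$ for the measure whose density is the minimum of the two densities. For $E\subset G$ define

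$$Q(E,\mu,\mu')=\int_E\|g\mu\wedge\mu'\|\,dg.$$

This expression is subadditive in each argument and is at most $|E|\min(\|\mu\|,\|\mu'\|)$. Also,

$$Q(E,\mu,\mu')=Q(E^{-1},\mu',\mu)=Q(g_1Eg_2^{-1},g_2\mu,g_1\mu'). \tag{4.1}$$

For $L\ge2$, an *$L$-approximate group* will mean a nonempty, symmetric, relatively compact open set $\Gamma\subset G$ such that $\Gamma^2$ is covered by at most $L$ left translates of $\Gamma$. We use Tao's continuous version of the Balog-Szemerédi-Gowers theorem [19, §5]:

*If $U$ is a nonempty relatively compact open set with $\|\chi_{U^{-1}}*\chi_U\|_2^2\ge|U|^3/L$, then $|U\cap\Gamma g_0|\ge L^{-C}|U|$ for some $L^C$-approximate group $\Gamma$ and some $g_0\in G$.*

LEMMA 4. *If $\Gamma$ is an $L$-approximate group, there is $x\in X$ with $d(gx,x)\le C\log L$ for all $g\in\Gamma$.*

The norm in the proof is that of Rota and Strang [16]. For the relation between growth and joint displacement, compare [2].

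*Proof of Lemma* 4. We have $|\Gamma^j|\le L^{j-1}|\Gamma|$. The compact set $\Omega_1$ is covered by finitely many left translates of $\Gamma$, and also by finitely many right translates. Hence $|\Omega_1g\Omega_1|\le C_\Gamma L^j$ for $g\in\Gamma^j$.

On the other hand, $\Omega_1g\Omega_1$ contains $Ke^{H^+(g)+H}K$ whenever $H\in\mathfrak a_+$ and $\rho(H)\le1$. So its measure is at least $ce^{2\ell(g)}$. It follows that $\|\operatorname{Ad}g\|\le e^{2\ell(g)}\le C'_\Gamma L^j$ on $\Gamma^j$. Therefore

$$\|Z\|'=\sup_{j\ge0}\ \sup_{g\in\Gamma^j}L^{-j}|\operatorname{Ad}(g)Z|$$

is a norm on $\mathfrak g$ for which every $\operatorname{Ad}g$, $g\in\Gamma$, has operator norm at most $L$. By John's theorem, there is a Euclidean norm for which these operators have norm at most $L\sqrt{\dim\mathfrak g}$. The same bound holds for their inverses, as $\Gamma$ is symmetric.

Thus $\Gamma$ moves some point of the Hadamard manifold of inner products on $\mathfrak g$ by at most $C\log L$. Up to a scale factor, $X$ is a complete totally geodesic $G$-invariant submanifold of this manifold. The nearest point projection onto $X$ is $G$-equivariant and $1$-Lipschitz, and it provides the point $x$. □

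LEMMA 5. *There is a constant $C_0$ with the following property. If $v\ge2$, if $|E|,\|\mu\|,\|\mu'\|\le v$, and if $Q(E,\mu,\mu')\ge1$, then there are $x,x'\in X$ with*

$$\|\mu\wedge\sigma_x\|\ge v^{-C_0},\qquad\|\mu'\wedge\sigma_{x'}\|\ge v^{-C_0}.$$

*Proof of Lemma* 5. By (4.1) it is enough to find $x$. The function $\Phi(g)=\|g\mu\wedge\mu'\|$ is continuous and at most $v$. The part of $E$ where $\Phi\le1/(2v)$ contributes at most $1/2$ to $Q$. Hence $\{\Phi>1/(2v)\}$ has measure at least $1/(2v)$, and it contains a relatively compact open set $U$ with $1/(4v)\le|U|\le1$.

Let $\pi$ be the quasi-regular unitary representation on $L^2(G/P)$, and let $f,f'$ be the densities of $\mu,\mu'$. Since $\Phi(g)\le\langle\pi(g)\sqrt f,\sqrt{f'}\rangle$, we have $\|\pi(\chi_U)\|\ge v^{-C}$. As $P$ is amenable, $\pi$ is weakly contained in the regular representation. With $\phi=\chi_{U^{-1}}*\chi_U$, (1.1) and Hölder's inequality give

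$$v^{-C}\le\|\pi(\phi)\|\le C\|\phi\|_{3/2}\le C\|\phi\|_1^{1/3}\|\phi\|_2^{2/3}\le C\|\phi\|_2^{2/3}.$$

Tao's theorem yields a $v^C$-approximate group $\Gamma$ with $|U\cap\Gamma g_0|\ge v^{-C}$. Let $x_1$ be the point given by Lemma 4, and put $x=g_0^{-1}x_1$. For some $R\le C\log v$, the set $F=\{g:d(gx,x_1)\le R\}$ contains $\Gamma g_0$. Thus $Q(F,\mu,\mu')\ge v^{-C}$.

By (4.1) we may assume that $x=x_1=o$. Then $F$ is left $K$-invariant and $|F|\le v^C$. The $K$-average of $\mu'$ is $\|\mu'\|\sigma$, so the concavity of the minimum gives

$$Q(F,\mu,\mu')\le\int_F\|\mu\wedge v\sigma_{g^{-1}o}\|\,dg\le|F|\,ve^{2R}\|\mu\wedge\sigma\|.$$

The lemma follows. □

## 5. Proof of the convolution theorem

The bound $T(E_1,E_2,E_3)\le v_1v_2$ is trivial. In rank one, the other half of (1.4) is (1.3). We therefore assume $r\ge2$ in Steps 1-3. Step 4 proves the opposite inequality in every rank.

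*Step* 1. *Passage to the boundary.* We will prove that if $|E|=v<\infty$ and $y\ge1$, then

$$Q(E,\mu,\mu')\le Cy^{m-1}\Big[\big(R^{r-1}v\|\mu\|\|\mu'\|\big)^{1/2}+e^{-y}v\|\mu\|\Big] \tag{5.1}$$

with $R=\log(e+v)$.

To deduce (1.4), let $\mu$ and $\mu'$ be the images of $\chi_{E_2}dg$ and $\chi_{E_3}dg$ under $G\to G/P$. The image of $\chi_{gE_2\cap E_3}\,dh$ is dominated both by $g\mu$ and by $\mu'$. Hence

$$T(E_1,E_2,E_3)=\int_{E_1}|gE_2\cap E_3|\,dg\le Q(E_1,\mu,\mu').$$

Now use (5.1) with $e^y=e+v_1v_2/D$.

By homogeneity, in proving (5.1) we may assume that $\|\mu\|=1$. We write $\gamma=\|\mu'\|$.

*Step* 2. *Sets of bounded diameter.* We first prove (5.1), for an arbitrary $R\ge1$, under the hypothesis

$$E\subset\{g:d(gx,x')\le R\}\quad\text{for some }x,x'\in X. \tag{5.2}$$

By (4.1) we may take $x=x'=o$.

Suppose to begin with that $E$ is left $K$-invariant and $\mu'=\gamma\sigma$. Let $\mu=f\sigma$ and $S(k)=\{H\in\mathfrak a_+:e^Hk^{-1}\in E\}$. Then $\int_{S(k)}J\,dH=vf_0(k)$ for a probability density $f_0$ on $K/M$. For $g=k_1e^Hk^{-1}$ we have $\|g\mu\wedge\mu'\|=\|\mu\wedge\gamma\sigma_{g^{-1}o}\|$, so (2.4) gives

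$$Q(E,\mu,\mu')\le\iint_{K\times K}\int_{S(k)}\min\Big\{f(k'),\frac{\gamma e^{-2\rho(H)}}{\Delta(k^{-1}k')}\Big\}J(H)\,dH\,dk\,dk'. \tag{5.3}$$

The set $S(k)$ lies in $\{|H|\le R\}$. Splitting it at $\rho(H)=t$, where $R^{r-1}e^{2t}=vf_0(k)$, we obtain

$$\int_{S(k)}e^{-3\rho(H)/2}J\,dH\le C\big(R^{r-1}e^{t/2}+vf_0(k)e^{-3t/2}\big)\le CR^{3(r-1)/4}(vf_0(k))^{1/4}.$$

Write $f_0(k)f(k')\Delta(k^{-1}k')=e^{-2Z}$ and $\gamma R^{r-1}/v=e^{-2y_0}$. In (5.3) use both $\min(a,b)\le a$ and $\min(a,b)\le a^{1/4}b^{3/4}$. The inner integral is then at most

$$Cvf_0(k)f(k')\min\{1,e^{3(Z-y_0)/2}\}.$$

Let $\mathbb P$ be the probability measure $f_0(k)f(k')\,dk\,dk'$. If $y_0\ge1$, Proposition 2 shows that $\mathbb P(Z>t)\le Cy_0^{m-1}e^{-t}$ for all $t\le y_0$. Consequently

$$Q(E,\mu,\mu')\le Cv\int_{-\infty}^{y_0}e^{3(t-y_0)/2}\,\mathbb P(Z>t)\,dt\le Cvy_0^{m-1}e^{-y_0}.$$

The right-hand side of (5.1) is $Cvy^{m-1}(e^{-y_0}+e^{-y})$. Its first term dominates our bound if $y_0\le y$, and its second term does so if $y_0\ge y$. If $y_0<1$, the trivial estimate $Q\le v$ suffices.

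Now let $E$ and $\mu'=f'\sigma$ be general, still subject to (5.2) with $x=x'=o$. Let $f'^*$ be the nonincreasing rearrangement of $f'$ on $(0,1)$, and put $s(g)=\int_K\chi_E(kg)\,dk$. For each $b\in K/M$, the function $k\mapsto f'(kb)$ is equimeasurable with $f'$. Hence, for $t\ge0$,

$$\int_K\chi_E(kg)\min\{t,f'(kb)\}\,dk\le\int_0^{s(g)}\min\{t,f'^*(\tau)\}\,d\tau.$$

Take for $t$ the density of $g\mu$ at $b$, and integrate in $b$ and $g$. This gives

$$Q(E,\mu,\mu')\le\int_0^1Q(E_\tau,\mu,f'^*(\tau)\sigma)\,d\tau,\qquad E_\tau=\{s>\tau\}.$$

The sets $E_\tau$ are left $K$-invariant and satisfy (5.2). Moreover $\int_0^1|E_\tau|\,d\tau=v$ and $\int_0^1f'^*=\gamma$. The special case and the Cauchy-Schwarz inequality now yield (5.1).

*Step* 3. *Reduction to sets of logarithmic diameter.* Let $E$ be arbitrary. If $v\le2$, if $\gamma\ge v$, or if $\gamma\le1/v$, then $v\min(1,\gamma)\le(2v\gamma)^{1/2}$ and (5.1) is trivial. So assume $v\ge2$ and $1/v\le\gamma\le v$. The bracket in (5.1) is then at least $1$, and we may discard bounded errors.

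We decompose the two measures greedily, as in a profile decomposition. If $\|\mu\wedge\sigma_x\|\ge v^{-C_0}$ for some $x$, subtract $\mu\wedge\sigma_x$ from $\mu$, and repeat with the remainder. Do the same with $\mu'$. Each process stops after at most $n=v^{C_0+1}$ steps, and gives

$$\mu=\mu_0+\sum_{i\ge1}\mu_i,\quad\mu_i\le\sigma_{x_i},\qquad\mu'=\mu'_0+\sum_{j\ge1}\mu'_j,\quad\mu'_j\le\sigma_{x'_j}.$$

By Lemma 5, $Q(E,\mu_0,\mu')<1$ and $Q(E,\mu,\mu_0')<1$. We may therefore discard $\mu_0$ and $\mu_0'$.

Let $F_{ij}=\{g:d(gx_i,x'_j)\le R_1\}$. Since $\|\sigma_{go}\wedge\sigma\|\le\varphi_2(g^{-1})$, (2.9) shows that

$$\|g\mu_i\wedge\mu'_j\|\le Ce^{-cd(gx_i,x'_j)}.$$

We can thus choose $R_1$, with $1\le R_1\le C\log v$, such that

$$\sum_{i,j}Q(E\setminus F_{ij},\mu_i,\mu_j')\le1. \tag{5.4}$$

We next show that the sets $F_{ij}$ have small overlaps:

$$|F_{ij}\cap F_{i'j'}|\le Ce^{CR_1}\exp\big(-c\max\{d(x_i,x_{i'}),d(x'_j,x'_{j'})\}\big). \tag{5.5}$$

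By inversion it suffices to treat $d(x_i,x_{i'})$. If $g_0$ and $g$ lie in the intersection, then $g_0^{-1}g$ moves both $x_i$ and $x_{i'}$ by at most $2R_1$. After a conjugation, we must therefore estimate $|B\cap hBh^{-1}|$, where $B=\{g:d(go,o)\le2R_1\}$ and $d(ho,o)=d(x_i,x_{i'})$. On $B$ we have $\varphi_2\ge ce^{-2R_1}$. The left $K$-invariance of $B$ and the functional equation of $\varphi_2$ give

$$|B\cap hBh^{-1}|\le Ce^{2R_1}\int_B\varphi_2(h^{-1}gh)\,dg=Ce^{2R_1}\varphi_2(h^{-1})\int_B\varphi_2(gh)\,dg\le Ce^{CR_1}\varphi_2(h^{-1}).$$

This proves (5.5).

There are at most $n^4$ intersections. So we can choose $R_2\le C\log v$ for which the union of those with $\max\{d(x_i,x_{i'}),d(x'_j,x'_{j'})\}>R_2$ has measure at most $1$. Remove this union from $E$. The error is at most $1$, because $\|\mu\|\le1$.

We now use the theorem of Lang and Schlichenmaier that a homogeneous Hadamard manifold has finite Nagata dimension [15, Proposition 2.5 and §3]. It says that for every $t>0$ the space $X$ is covered by at most $C$ families of sets, where each set has diameter at most $Ct$, and points in different sets of the same family are more than $t$ apart.

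Apply this with $t=R_2$, and assign each $x_i$ and each $x'_j$ to one set that contains it. By subadditivity, at the cost of a constant factor, we may assume that all the $x_i$ are assigned to one family, and likewise all the $x'_j$. The indices then fall into clusters $I$ and $I'$, respectively. Put

$$\mu_I=\sum_{i\in I}\mu_i,\qquad\mu'_{I'}=\sum_{j\in I'}\mu'_j,\qquad E_{II'}=E\cap\bigcup_{i\in I,\,j\in I'}F_{ij}.$$

The sets $E_{II'}$ are pairwise disjoint, since we removed the overlaps. Each of them satisfies (5.2) with $R\le R_1+CR_2\le C\log v$. By (5.4) and Step 2, up to bounded errors and a constant factor, $Q(E,\mu,\mu')$ is at most

$$\sum_{I,I'}Q(E_{II'},\mu_I,\mu'_{I'})\le Cy^{m-1}\sum_{I,I'}\Big[\big((\log v)^{r-1}|E_{II'}|\,\|\mu_I\|\,\|\mu'_{I'}\|\big)^{1/2}+e^{-y}|E_{II'}|\,\|\mu_I\|\Big].$$

We have $\sum|E_{II'}|\le v$ and $\sum\|\mu_I\|\|\mu'_{I'}\|\le\gamma$. The Cauchy-Schwarz inequality gives (5.1), and so (1.4) is proved.

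*Step* 4. *The lower bound.* Let $s_1\le s_2\le s_3$, and put $v_j=|\Omega_{s_j}|$ and $y=s_1+s_2-s_3$. Thus $y\le s_1$. Write $\mathcal T(s_1,s_2,s_3)=T(\Omega_{s_1},\Omega_{s_2},\Omega_{s_3})$, and let $C_*$ be a large constant.

Suppose that $y\le C_*$, and let $t=\max(y,0)/2$. Then $\Omega_{s_1-t}\Omega_{s_2-t}\subset\Omega_{s_3}$ and $t\le\min(s_1/2,C_*)$. Hence

$$\mathcal T(s_1,s_2,s_3)\ge|\Omega_{s_1-t}||\Omega_{s_2-t}|\ge cv_1v_2,$$

as required.

Suppose that $y>C_*$. Then $s_1>C_*$ and $s_2\le s_3\le2s_2$, so (2.3) gives $v_1v_2/D\approx e^y$. It suffices to prove that

$$\mathcal T(s_1,s_2,s_3)\ge cv_1v_2\,y^{m-1}e^{-y}. \tag{5.6}$$

Fix $\varepsilon\in(0,1)$ so that, for large $s$, the elements with $\alpha(H^+(g))\ge4\varepsilon s$ for all $\alpha$ fill a fixed proportion of $\Omega_s$. Lemma 1(b) then proves (5.6) whenever $s_1$ is large and $1\le y\le\varepsilon s_1$.

To cover the whole range we use the inequality

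$$\mathcal T(s_1,s_2,s_3)\ge e^{2t}\,\mathcal T(s_1-t,s_2-t,s_3),\qquad0\le t<s_1. \tag{5.7}$$

Indeed, $\mathcal T(s_1,s_2,s_3)=\int_{\Omega_{s_3}}|\Omega_{s_1}\cap g\Omega_{s_2}|\,dg$. The set $\Omega_{s_1-t}\cap g\Omega_{s_2-t}$ has the form $F_0K$ with $F_0\subset\overline NA$. The set $F_0e^{tH_\rho}K$ is contained in $\Omega_{s_1}\cap g\Omega_{s_2}$, and by (2.2) its measure is $e^{2t}|F_0K|$. This proves (5.7).

Take $y'=\varepsilon y/2$ and $t=(y-y')/2\le s_1/2$. If $C_*$ is large enough, the case already proved applies to $(s_1-t,s_2-t,s_3)$, with $y'$ in place of $y$. Since $|\Omega_{s_j-t}|\approx e^{-2t}v_j$ for $j=1,2$, (5.7) gives

$$\mathcal T(s_1,s_2,s_3)\ge ce^{-2t}v_1v_2\,y'^{m-1}e^{-y'}\ge cv_1v_2\,y^{m-1}e^{-y}.$$

This completes the proof of Theorem A. □

## 6. A general rearrangement inequality

For $E\subset G$ of finite positive measure, let $E^\star$ be the set $\Omega_s$ of the same measure. Put $E^\star=\emptyset$ if $|E|=0$, and $E^\star=G$ if $|E|=\infty$. For measurable $f\ge0$ define

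$$f^\star=\int_0^\infty\chi_{\{f>\lambda\}^\star}\,d\lambda.$$

This is a $K$-bi-invariant function, nonincreasing in $\ell$ and equimeasurable with $f$.

THEOREM 6. *For all nonnegative measurable functions $f_1,f_2,f_3$ on $G$,*

$$T(f_1,f_2,f_3)\le C\,T(f_1^\star,f_2^\star,f_3^\star).$$

*Proof of Theorem* 6. For sets of finite measure, combine the two halves of Theorem A with the symmetries of $T$ and the identity $\Omega_s^{-1}=\Omega_s$. Sets of infinite measure follow by monotone convergence. For functions, integrate over the three families of level sets. □

COROLLARY 7. *Let $1<p\le2$ and $a\ge0$. The inclusion*

$$L^{p,1}(\log L)^a(G)*L^p(G)\subseteq L^p(G)$$

*holds if and only if $a\ge a_p$, where $a_p=(r-1)/p'$ for $p<2$, and $a_2=\kappa+1=m+(r-1)/2$.*

*Proof of Corollary* 7. By Herz's theorem ([8], [5]), convolution by a nonnegative $K$-bi-invariant function $f$ has norm $\int f\varphi_p$ on $L^p(G)$. Theorem 6 therefore shows that, for every $f$ and $h$,

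$$\|f*h\|_p\le C\|h\|_p\int_G|f|^\star\varphi_p.$$

By (2.2) and (2.9), for $s\ge1$ the integral $\int_{\Omega_s}\varphi_p$ is comparable to $s^{r-1}e^{2s/p}$ if $p<2$, and to $s^{m+r-1}e^s$ if $p=2$. In both cases (2.3) gives

$$\int_{\Omega_s}\varphi_p\approx|\Omega_s|^{1/p}\log^{a_p}(e+|\Omega_s|),$$

with constants depending on $p$. For $s\le1$ the integral is at most $|\Omega_s|\le C|\Omega_s|^{1/p}$. Integration over level sets proves that $a\ge a_p$ is sufficient. The functions $f=\chi_{\Omega_s}$, with $s\to\infty$, show that it is necessary. □
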